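\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\f}{\varphi}
\newcommand{\Epi}{\mathrm{Epi}}
\newcommand{\dom}{\mathrm{dom}}

\title{Mahler's inequality and an exponential improvement towards Kalai's $3^n$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a polytope of dimension $n$ with $f(K)$ non-empty faces. Kalai's conjecture, the combinatorial counterpart of Mahler's conjecture, predicts that $f(K)\ge3^n$ if $K$ is centrally symmetric. We prove that $f(K)\ge 28^{n/4}>2.3^n$ for all such $K$. This is an exponential improvement on the bound $2^{n+1}-1$ that holds without symmetry. The main step is to show that every polytope has at most $n!\,f(K)^4/14^n$ flags, which we do by encoding most of a random flag in a single face. We conclude with an inequality of Winter \cite{W} and the lower bound for the volume product.
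\end{abstract}

\section{Introduction}
Among symmetric convex bodies, the Hanner polytopes are expected to be the simplest ones, both for volume and for combinatorics. These are the polytopes built from symmetric segments by Cartesian products and polarity (symmetric always means $K=-K$). Let $K^*$ be the polar of a symmetric convex body $K\subset\R^n$ and let $P(K)=|K||K^*|$ be its volume product. Mahler \cite{Mah} conjectured that
\begin{equation}\label{eq:mahler}
P(K)\ge\frac{4^n}{n!},
\end{equation}
which is the value taken by every Hanner polytope. He settled the case $n=2$, and Iriyeh and Shibata \cite{IS} settled the case $n=3$. The functional form of \eqref{eq:mahler}, for even convex functions, was obtained in dimension $2$ by Fradelizi and Nakhle \cite{FN}. In general dimension, Kuperberg \cite{Ku} showed that $P(K)\ge\pi^n/n!$, and a proof of \eqref{eq:mahler} for all $n$ has now been given in a preprint of OpenAI \cite{O}.\\

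The combinatorial side of the problem was formulated by Kalai \cite{Ka} in 1989. For a polytope $K$ of dimension $n$, let $f(K)$ be the number of its non-empty faces, $K$ included. Let $\Phi(K)$ be the number of its flags, that is, of its maximal chains of faces. Hanner polytopes have $f(K)=3^n$ and $\Phi(K)=2^nn!$, and Kalai asked whether both values are minimal among symmetric polytopes. Winter \cite{W} recently proved that
\begin{equation}\label{eq:winter-sym}
P(K)\le\frac{2^n}{(n!)^2}\,\Phi(K),
\end{equation}
so that the question on flags is answered by \eqref{eq:mahler}. The question on faces is the subject of this paper.

\begin{conj}[Kalai]\label{conj}
Every symmetric polytope $K$ of dimension $n$ satisfies $f(K)\ge3^n$.
\end{conj}

For simple and for simplicial polytopes, Conjecture \ref{conj} follows from a theorem of Stanley \cite{St1}, which extends earlier work of B\'ar\'any and Lov\'asz \cite{BL}. It was proved for $n\le4$ by Sanyal, Werner and Ziegler \cite{SWZ}, for Hansen polytopes of split graphs by Freij, Henze, Schmitt and Ziegler \cite{FHSZ}, and for unconditional polytopes by Chambers and Portnoy \cite{CP} and by Sanyal and Winter \cite{SW}, who also treat locally anti-blocking polytopes. Any polytope, symmetric or not, has at least as many faces as the simplex, namely $2^{n+1}-1$. To our knowledge, no bound $f(K)\ge c^n$ with $c>2$ was known for general symmetric polytopes.

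We do not prove Conjecture \ref{conj}, but we obtain such a bound. Our main result, Theorem \ref{thm:sym}, states that every symmetric polytope of dimension $n$ satisfies
\[
P(K)\le\frac{f(K)^4}{7^n\,n!}\qquad\hbox{and hence}\qquad f(K)\ge28^{n/4}>2.3^n.
\]
The preprint \cite{O} is used only to pass from the first inequality to the second. With Kuperberg's theorem in its place, one still gets $f(K)>2.16^n$. We also obtain an exponential improvement for every polytope whose difference body is exponentially smaller than that of a simplex of the same volume, and a version for even convex functions.

In view of \eqref{eq:winter-sym}, what has to be shown is that a polytope with many flags has many faces. This holds without any symmetry. We prove in Theorem \ref{thm:flags} that, for every polytope $K$ of dimension $n$ and every real $\theta\ge3$,
\[
\frac{\Phi(K)}{n!}\le\frac{f(K)^\theta}{(2^\theta-2)^n}.
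\]
The point is that the exponent $\theta$ does not depend on the dimension. For simplicial polytopes, estimates of this kind follow from the Kruskal--Katona theorem, but in general the faces and the quotients of $K$ may themselves have many more flags than a simplex. Our proof follows the entropy of a random flag. Two of its ingredients are borrowed. Lemma \ref{lem:KK} adapts the entropic proof of the Kruskal--Katona theorem due to Chao and Yu \cite{CY}. The moves on flags in Lemma \ref{lem:basis} are those of promotion on Eulerian posets, see Stanley \cite{St2}, and the array of faces in Proposition \ref{prop:middle} is modelled on Fomin's growth diagrams. The new ingredient is a way to replace a face by a random complement, which preserves the law of the flag and has large entropy.

Section 2 contains the facts that we need on random flags. The random complements are constructed in Section 3. They are used in Section 4 to bound the number of flags by the number of faces. The consequences for symmetric polytopes and for even convex functions are drawn in Section 5.

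\section{General results on flags and entropy}

By a cone of dimension $r$ we mean a pointed polyhedral cone $C\subset\R^r$ with non-empty interior. Its faces, including $\{0\}$ and $C$, form a lattice. The meet of two faces is $A\cap B$, their join $A\vee B$ is the smallest face containing both, and the rank of a face is its dimension. If $C$ is the cone over a polytope $K$ of dimension $r-1$, then $C$ has $f(K)+1$ faces and $\Phi(K)$ flags. We use the following standard facts, see Chapter 2 of \cite{Z}.
\begin{enumerate}
\item If $A\subset B$ are faces of ranks $a<b$, then the interval $[A,B]$ is the face lattice of a cone of dimension $b-a$.
\item If moreover $b-a=2$, then exactly two faces lie strictly between $A$ and $B$.
\item Reversing the order gives the face lattice of the dual cone, whose extreme rays are spanned by the normal vectors of the facets of $C$.
\end{enumerate}

We write $H(Y)$ for the Shannon entropy of a random variable with finitely many values, and $H(Y\,|\,X)$ for the conditional entropy, with natural logarithms. We use the chain rule, the fact that conditioning does not increase entropy, and the bound $H(Y)\le\log N$ when $Y$ takes at most $N$ values.

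Fix a cone $C$ of dimension $r$, and let $F_0\subset F_1\subset\dots\subset F_r$ be a uniformly distributed flag of $C$, where $F_j$ has rank $j$. It has the following Markov property: given $F_0,\dots,F_a$ and $F_b,\dots,F_r$, the chain $(F_a,\dots,F_b)$ is a uniformly distributed flag of $[F_a,F_b]$. For $0\le a<b\le r$, we define
\[
\nu(a,b)=H(F_{a+1}\,|\,F_a,F_b)-\log(b-a)\quad\hbox{and}\quad \Delta(a,b)=\sum_{j=a}^{b-1}\nu(j,b).
\]
The chain rule and the Markov property give
\begin{equation}\label{eq:Delta}
H(F_a,F_{a+1},\dots,F_b\,|\,F_a,F_b)=\log\big((b-a)!\big)+\Delta(a,b).
\end{equation}
Thus $\Delta(a,b)$ compares the number of flags of $[F_a,F_b]$ with that of a simplicial cone.

\begin{lemma}\label{lem:basis}
Let $(G_0,\dots,G_\ell)$ be a uniformly distributed flag of a cone of dimension $\ell\ge2$.
\begin{enumerate}
\item There are random extreme rays $R_1,\dots,R_\ell$, each with the same law as $G_1$, which are always linearly independent.
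\item There are random facets $S_1,\dots,S_\ell$, each with the same law as $G_{\ell-1}$, whose normal vectors are always linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
1. For $0<i<\ell$, let $\tau_i$ be the involution on the set of flags which replaces the face of rank $i$ by the other face lying between its two neighbours. Fix $1\le j\le\ell$, and apply $\tau_{j-1},\tau_{j-2},\dots,\tau_1$, in this order, to $(G_0,\dots,G_\ell)$. The resulting flag $(G_0',\dots,G_\ell')$ is again uniformly distributed, so $R_j:=G_1'$ has the same law as $G_1$.

We claim that $G_i'\cap G_{j-1}=G_{i-1}$ for $1\le i\le j$. This is clear for $i=j$, since $G_j'=G_j$. For $i<j$, the faces $G_i$ and $G_i'$ are the two faces strictly between $G_{i-1}$ and $G_{i+1}'$. So, if the claim holds for $i+1$, then
\[
G_i'\cap G_{j-1}=G_i'\cap G_{i+1}'\cap G_{j-1}=G_i'\cap G_i=G_{i-1}.
\]
In particular, the ray $R_j$ lies in $G_j$ but not in $G_{j-1}$. A face is the intersection of the cone with its linear span, so $R_j$ is not in the span of $G_{j-1}$. This span contains $R_1,\dots,R_{j-1}$, which proves the independence.\\
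2. Apply the first assertion to the dual cone.
\end{proof}

\begin{lemma}\label{lem:mono}
For every $a$, the function $b\mapsto\nu(a,b)$ is non-decreasing. In particular, $\nu$ and $\Delta$ are non-negative.
\end{lemma}

\begin{proof}
Let $\ell=b-a\ge2$. We condition on the values of $F_a$ and $F_b$, and we regard $[F_a,F_b]$ as the face lattice of a cone of dimension $\ell$. Then $Y=F_{a+1}$ is an extreme ray and $X=F_{b-1}$ is a facet containing it. Let $q$ be the law of $Y$, and let $q(\cdot\,|\,x)$ be its law given $X=x$. A fixed facet $x$ contains at most $\ell-1$ of the rays $R_j$ of Lemma \ref{lem:basis}. Taking expectations gives $\sum_{y\subset x}q(y)\le(\ell-1)/\ell$. Hence, by Jensen's inequality,
\[
H(Y\,|\,X)-H(Y)=\E\log\frac{q(Y)}{q(Y\,|\,X)}\le\log\E\sum_{y\subset X}q(y)\le\log\frac{\ell-1}{\ell}.
\]
We now average over $F_a$ and $F_b$. The Markov property gives $H(F_{a+1}\,|\,F_a,F_{b-1},F_b)=H(F_{a+1}\,|\,F_a,F_{b-1})$, so we obtain $\nu(a,b-1)\le\nu(a,b)$. The last assertion follows from $\nu(a,a+1)=0$.
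\end{proof}

The next lemma will control the two ends of the flag. As in \cite{CY}, the proof mixes two random variables that have the same law.

\begin{lemma}\label{lem:KK}
For $1\le j\le r$, let $\beta_j=\exp H(F_{j-1}\,|\,F_j)$. Then $\beta_1=1$, and $\beta_{j+1}\ge\beta_j+1$ for $1\le j<r$.
\end{lemma}

\begin{proof}
Since $F_0=\{0\}$, one has $\beta_1=1$. Let $F_j'\ne F_j$ be the other face strictly between $F_{j-1}$ and $F_{j+1}$. The pairs $(F_j',F_{j+1})$ and $(F_j,F_{j+1})$ have the same law, because $\tau_j$ is a bijection. Given $F_j$ and $F_{j+1}$, the faces $F_j'$ and $F_{j-1}=F_j\cap F_j'$ determine each other. Thus
\[
H(F_j'\,|\,F_j,F_{j+1})=H(F_{j-1}\,|\,F_j,F_{j+1})=\log\beta_j.
\]
Using an independent coin, let $Z=F_j$ with probability $p=1/(1+\beta_j)$, and $Z=F_j'$ otherwise. The pair $(Z,F_{j+1})$ has the same law as $(F_j,F_{j+1})$, and the outcome of the coin can be read from $Z$ and $F_j$. Therefore
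\begin{align*}
\log\beta_{j+1}=H(Z\,|\,F_{j+1})&\ge H(Z\,|\,F_j,F_{j+1})\\
&=-p\log p-(1-p)\log(1-p)+(1-p)\log\beta_j=\log(1+\beta_j).\qedhere
\end{align*}
\end{proof}

\section{General results on random complements}

A random chain of faces of $C$, with fixed ranks $t_0<\dots<t_m$, is called \emph{typical} if it has the same law as $(F_{t_0},\dots,F_{t_m})$. For faces $A\subset X\subset B$, a \emph{complement} of $X$ in $[A,B]$ is a face $Y$ such that
\[
X\cap Y=A\quad\hbox{and}\quad X\vee Y=B.
\]
Let $0\le a<c<b\le r$. An \emph{exchange} of type $(a,c,b)$ assigns to each chain $A\subset X\subset B$ of ranks $a,c,b$ a probability measure on the complements of $X$ in $[A,B]$ of rank $a+b-c$, with the following property: if $(A,X,B)$ is typical and $Y$ is drawn from this measure, then $(A,Y,B)$ is typical. In this situation, we call $H(Y\,|\,A,X,B)$ the \emph{gain} of the exchange.

\begin{remark}\label{rem:use}
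Let $A,X,B$ be consecutive members of a longer typical chain, and let $Y$ be drawn by an exchange, independently of all previous choices given $(A,X,B)$. Then the chain obtained by replacing $X$ by $Y$ is typical. Moreover, the entropy of $Y$ given all previous choices equals the gain.
\end{remark}

\begin{proof}
By the Markov property, $X$ is independent of the rest of the chain given $(A,B)$, so the same is true of $Y$. Given $(A,B)$, the face $Y$ has the law of the face of the same rank in a uniformly distributed flag of $[A,B]$. This proves the first assertion. The second one follows from the conditional independence of $Y$ and the previous choices.
\end{proof}

\begin{lemma}\label{lem:short}
Let $0\le a$ and $a+2\le b\le r$. There is an exchange of type $(a,b-1,b)$ with gain at least $\nu(a,b)$.
\end{lemma}

\begin{proof}
Fix faces $A\subset B$ of ranks $a$ and $b$, and regard $[A,B]$ as the face lattice of a cone of dimension $\ell=b-a$. Let $p$ and $q$ be the laws of the facet and of the extreme ray in a uniformly distributed flag of this cone. Take the families $(S_i)$ and $(R_j)$ of Lemma \ref{lem:basis}, independent of each other. Let $u_i$ be a normal vector of $S_i$ and let $v_j$ span $R_j$. Both families of vectors are bases, so the matrix $(\langle u_i,v_j\rangle)$ has non-zero determinant. Hence there is a permutation $\sigma$, depending on the two families, such that $R_{\sigma(i)}\not\subset S_i$ for every $i$.

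Let $I$ be uniformly distributed in $\{1,\dots,\ell\}$ and independent of the two families, and put $X=S_I$ and $Y=R_{\sigma(I)}$. An extreme ray outside a facet is a complement of this facet, so $Y$ is a complement of $X$. Given the two families, both $I$ and $\sigma(I)$ are uniformly distributed. So $X$ has law $p$ and $Y$ has law $q$. Moreover,
\[
\Prob(X=x,\,Y=y)\le\frac1\ell\sum_{i,j=1}^\ell\Prob(S_i=x,\,R_j=y)=\ell\,p(x)q(y).
\]
Thus $\Prob(Y=y\,|\,X=x)\le\ell\,q(y)$, which gives $H(Y\,|\,X)\ge H(Y)-\log\ell$.

We assign to the chain $(A,x,B)$ the law of $Y$ given $X=x$. This is an exchange. Averaging the last inequality over $(A,B)=(F_a,F_b)$ shows that its gain is at least $\nu(a,b)$.
\end{proof}

Repeating this operation produces a single complement whose entropy accounts for all the additional flags in one half of the interval.

\begin{proposition}\label{prop:long}
Let $0\le a<c<b\le r$ with $c-a=b-c$. There is an exchange of type $(a,c,b)$ with gain at least $\Delta(a,c)$, and there is one with gain at least $\Delta(c,b)$.
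\end{proposition}

\begin{proof}
Put $w=c-a$. Given a chain $A\subset X\subset B$ of ranks $a,c,b$, choose a uniformly distributed flag $X=X_0\subset X_1\subset\dots\subset X_w=B$ of $[X,B]$, and put $Y_0=A$. For $i=1,\dots,w$, use Lemma \ref{lem:short} to draw a complement $Y_i$ of $X_{i-1}$ in $[Y_{i-1},X_i]$. It has rank $a+i$, and
\[
Y_i\cap X_{i-1}=Y_{i-1},\qquad Y_i\vee X_{i-1}=X_i.
\]
Let $Y=Y_w$. By downward induction on $i$, the first relation gives $Y\cap X_i=Y_i$ for all $i$. By upward induction, the second one gives $X_i\subset Y\vee X$ for all $i$. Hence $Y$ is a complement of $X$ in $[A,B]$, of rank $c$.

Assume now that $(A,X,B)$ is typical. Then $(Y_0,X_0,\dots,X_w)$ is typical, and by Remark \ref{rem:use} so is $(Y_0,\dots,Y_i,X_i,\dots,X_w)$ for every $i$. In particular $(A,Y,B)$ is typical, so we have defined an exchange. Since $Y_i=Y\cap X_i$, the chain rule, Lemma \ref{lem:short} and Lemma \ref{lem:mono} give
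\begin{align*}
H(Y\,|\,A,X,B)&\ge H(Y\,|\,A,X_0,\dots,X_w)=H(Y_1,\dots,Y_w\,|\,A,X_0,\dots,X_w)\\
&\ge\sum_{i=1}^w\nu(a+i-1,c+i)\ge\sum_{i=1}^w\nu(a+i-1,c)=\Delta(a,c).
\end{align*}
Complements and typical chains are preserved when the order of the lattice is reversed. By \eqref{eq:Delta}, the quantity $\Delta(r-b,r-c)$ of the dual cone equals the quantity $\Delta(c,b)$ of $C$. So the second assertion is the first one applied to the dual cone.
\end{proof}

\section{Proof of the bound on the number of flags}

\begin{thm}\label{thm:flags}
Let $K$ be a polytope of dimension $n\ge1$ and let $\theta\ge3$. Then
\[
\frac{\Phi(K)}{n!}\le\frac{f(K)^\theta}{(2^\theta-2)^n}.
\]
In particular, $\Phi(K)\le n!\,f(K)^4/14^n$.
\end{thm}

The plan of the proof is the following. We consider a cone $C$ with $N$ faces and $\Phi(C)$ flags, of dimension
\[
r=2k+6w,\qquad\hbox{where $0<k<w$ are integers,}
\]
and we put $s_i=k+iw$ for $0\le i\le6$. We have to bound the entropy of a uniformly distributed flag, which is $\log\Phi(C)$. We reveal the flag in four stages: first $F_{s_3}$, then $F_{s_1}$ and $F_{s_5}$, then all the faces with ranks between $s_0$ and $s_6$, and last the two ends. Each of the first three stages is encoded in one face, up to the entropy $6\log w!$ that six simplicial intervals of length $w$ would carry. The last stage is compared with the third one by Lemma \ref{lem:KK}. Taking Cartesian powers then removes the error terms and the restriction on the dimension.

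\subsection{The middle of the flag}

We denote the entropy of the third stage by
\[
D=H(F_{s_0},F_{s_0+1},\dots,F_{s_6}\,|\,F_{s_1},F_{s_3},F_{s_5}).
\]

\begin{proposition}\label{prop:middle}
One has
\[
H(F_{s_3})\le\log N,\qquad H(F_{s_1},F_{s_5}\,|\,F_{s_3})\le\log N\qquad\hbox{and}\qquad D\le\log N+6\log w!.
\]
\end{proposition}

\begin{proof}
The first inequality is clear. By Proposition \ref{prop:long}, the face $F_{s_3}$ has a complement $Y$ in $[F_{s_1},F_{s_5}]$. Since $F_{s_1}=Y\cap F_{s_3}$ and $F_{s_5}=Y\vee F_{s_3}$, the second entropy is at most $H(Y)\le\log N$.

For the third inequality, we construct an array of faces $X_{ij}$, where $X_{ij}$ has rank $s_{i+j}$. We start from the typical chain
\[
(X_{00},X_{01},X_{11},X_{12},X_{22},X_{23},X_{33})=(F_{s_0},F_{s_1},F_{s_2},F_{s_3},F_{s_4},F_{s_5},F_{s_6}),
\]
and we perform the following six exchanges, in this order. All of them are given by Proposition~\ref{prop:long}.
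\[
\begin{array}{c|c|c|c}
\hbox{old face}&\hbox{new face}&\hbox{interval}&\hbox{gain at least}\\ \hline
X_{01}&X_{10}&[X_{00},X_{11}]&\Delta(s_0,s_1)\\
X_{12}&X_{21}&[X_{11},X_{22}]&\Delta(s_2,s_3)\\
X_{23}&X_{32}&[X_{22},X_{33}]&\Delta(s_5,s_6)\\
X_{11}&X_{20}&[X_{10},X_{21}]&\Delta(s_1,s_2)\\
X_{22}&X_{31}&[X_{21},X_{32}]&\Delta(s_4,s_5)\\
X_{21}&X_{30}&[X_{20},X_{31}]&\Delta(s_3,s_4)
\end{array}
\]
At each step, the endpoints of the interval are the two neighbours of the old face in the current chain. So the chain remains typical, by Remark \ref{rem:use}. Let $\mathbf X$ be the family of all thirteen faces, and let $G=(G_1,G_2,G_3)$, where $G_i=X_{i-1,i}=F_{s_{2i-1}}$. The chain rule gives
\begin{equation}\label{eq:array}
H(\mathbf X\,|\,G)\ge H(F_{s_0},F_{s_2},F_{s_4},F_{s_6}\,|\,G)+\sum_{i=0}^5\Delta(s_i,s_{i+1})=D-6\log w!,
\end{equation}
where the equality comes from \eqref{eq:Delta} and the Markov property.

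We now show that $X_{30}$ and $G$ determine $\mathbf X$. By construction, for $0\le j<i\le3$,
\begin{equation}\label{eq:square}
X_{ij}\cap X_{i-1,j+1}=X_{i-1,j}\quad\hbox{and}\quad X_{ij}\vee X_{i-1,j+1}=X_{i,j+1}.
\end{equation}
We claim that, for the same indices,
\begin{equation}\label{eq:decode}
X_{ij}\cap G_i=X_{i-1,j}\quad\hbox{and}\quad X_{ij}\vee G_{j+1}=X_{i,j+1}.
\end{equation}
For $i-j=1$ this is \eqref{eq:square}. For $i-j>1$, induction on $i-j$ and \eqref{eq:square} give
\begin{align*}
X_{ij}\cap G_i&=X_{ij}\cap X_{i,j+1}\cap G_i=X_{ij}\cap X_{i-1,j+1}=X_{i-1,j},\\
X_{ij}\vee G_{j+1}&=X_{ij}\vee X_{i-1,j}\vee G_{j+1}=X_{ij}\vee X_{i-1,j+1}=X_{i,j+1}.
\end{align*}
The first identity in \eqref{eq:decode} recovers $X_{20}$, $X_{10}$ and $X_{00}$ from $X_{30}$ and $G$. The second one then recovers $X_{i1},\dots,X_{ii}$ from $X_{i0}$ and $G$. Hence $H(\mathbf X\,|\,G)=H(X_{30}\,|\,G)\le\log N$, and we conclude by \eqref{eq:array}.
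\end{proof}

\subsection{The two ends of the flag}

We put $g(x)=x\log x-x$, and we define $\lambda>0$ by
\[
2^\lambda=\frac{w}{w-k}.
\]
The entropies of the two ends, and of the parts of the flag next to them, are
\begin{align*}
E_-&=H(F_0,F_1,\dots,F_{s_0}\,|\,F_{s_0}),& D_-&=H(F_{s_0},F_{s_0+1},\dots,F_{s_1}\,|\,F_{s_1}),\\
E_+&=H(F_{s_6},F_{s_6+1},\dots,F_r\,|\,F_{s_6}),& D_+&=H(F_{s_5},F_{s_5+1},\dots,F_{s_6}\,|\,F_{s_5}).
\end{align*}

\begin{lemma}\label{lem:ends}
For both signs, one has
\[
E_\pm\le\lambda D_\pm+g(w)-g(w-k)-\lambda\big(g(2w)-g(w)\big)+\lambda\log(1+w).
\]
\end{lemma}

\begin{proof}
By duality, it is enough to treat $E_-$. With the notation of Lemma \ref{lem:KK}, the Markov property gives $E_-=\sum_{j=1}^k\log\beta_j$ and $D_-=\sum_{j=k+1}^{k+w}\log\beta_j$. Let $\gamma=\beta_k+1$. By Lemma \ref{lem:KK}, one has $\gamma\ge k+1$ and
\[
E_-\le\sum_{i=1}^{k}\log(\gamma-i)\le\int_{\gamma-k}^{\gamma}\log x\,dx,
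\]
\[
D_-\ge\sum_{i=0}^{w-1}\log(\gamma+i)=\sum_{i=1}^{w}\log(\gamma+i)-\log\frac{\gamma+w}{\gamma}\ge\int_\gamma^{\gamma+w}\log x\,dx-\log(1+w).
\]
Thus $E_--\lambda D_-\le\psi(\gamma)+\lambda\log(1+w)$, where, for $x>k$,
\[
\psi(x)=g(x)-g(x-k)-\lambda\big(g(x+w)-g(x)\big).
\]
In the variable $u=1/x$, one has $\psi'(x)=-\log(1-ku)-\lambda\log(1+wu)$. This is a convex function of $u\in[0,1/k)$. It vanishes at $u=0$, and also at $u=1/w$ by the choice of $\lambda$. Hence $\psi'\ge0$ on $(k,w]$ and $\psi'\le0$ on $[w,+\infty)$, so that $\psi(\gamma)\le\psi(w)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:flags}]
We first consider the cone $C$ above, and we put $\theta=3+\lambda$. By the chain rule and the Markov property,
\[
\log\Phi(C)=H(F_{s_3})+H(F_{s_1},F_{s_5}\,|\,F_{s_3})+D+E_-+E_+.
\]
In the same way, using \eqref{eq:Delta} and Lemma \ref{lem:mono},
\[
D=D_-+D_++2\log(2w)!+\Delta(s_1,s_3)+\Delta(s_3,s_5)\ge D_-+D_++2\log(2w)!.
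\]
We apply Lemma \ref{lem:ends}, then Proposition \ref{prop:middle}, together with Stirling's formula $\log w!=g(w)+O(\log w)$. With implied constants depending only on $\lambda$, this gives
\begin{align*}
\log\Phi(C)&\le2\log N+(1+\lambda)D+2(1+\lambda)g(w)-2g(w-k)-4\lambda g(2w)+O(\log r)\\
&\le\theta\log N+8(1+\lambda)g(w)-2g(w-k)-4\lambda g(2w)+O(\log r).
\end{align*}
Since $g(2w)=2g(w)+2w\log2$ and $2^{-\lambda}w=w-k$, one has
\[
8(1+\lambda)g(w)-4\lambda g(2w)=8g(w)-8\lambda w\log2=8w\log\frac{w-k}{e}.
\]
Moreover, $8w-2(w-k)=r$ and $r=(2^\theta-2)(w-k)$. Therefore
\begin{equation}\label{eq:cone}
\log\Phi(C)\le\theta\log N+r\log\frac re-r\log(2^\theta-2)+O(\log r).
\end{equation}

Now let $K$ be any polytope of dimension $n$. Fix integers $0<k_0<w_0$, and put
\[
r_0=2k_0+6w_0\quad\hbox{and}\quad\theta=3+\log_2\frac{w_0}{w_0-k_0}.
\]
These values of $\theta$ are dense in $[3,+\infty)$, so by continuity it is enough to prove the theorem for them. For $m\ge1$, let $C$ be the cone over the Cartesian product $K^{mr_0}\times[0,1]^{r_0-1}$. Its dimension is $r=(mn+1)r_0$, so \eqref{eq:cone} applies with $k=(mn+1)k_0$ and $w=(mn+1)w_0$.

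The non-empty faces of a product are the products of non-empty faces of the factors, and its flags are obtained by interleaving flags of the factors. Hence both $f(L)$ and $\Phi(L)/(\dim L)!$ are multiplicative in the polytope $L$. As $m\to+\infty$, this gives
\[
\log N=mr_0\log f(K)+O(1)\quad\hbox{and}\quad\log\Phi(C)=mr_0\log\frac{\Phi(K)}{n!}+r\log\frac re+O(\log r).
\]
We insert these expressions in \eqref{eq:cone}, divide by $mr_0$ and let $m\to+\infty$. We obtain
\[
\log\frac{\Phi(K)}{n!}\le\theta\log f(K)-n\log(2^\theta-2).\qedhere
\]
\end{proof}

\section{The inequality for symmetric polytopes}

\begin{thm}\label{thm:sym}
Let $K$ be a symmetric polytope of dimension $n\ge1$ in $\R^n$. Then
\[
P(K)\le\frac{f(K)^4}{7^n\,n!}\qquad\hbox{and}\qquad f(K)\ge28^{n/4}>2.3^n.
\]
\end{thm}

The link with the volume is the following theorem of Winter \cite{W}, of which \eqref{eq:winter-sym} is the symmetric case. Since it is recent, we recall his argument.

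\begin{proposition}[Winter]\label{prop:winter}
Every polytope $K$ of dimension $n$ in $\R^n$ satisfies $|K|\,|(K-K)^*|\le\Phi(K)/(n!)^2$.
\end{proposition}

\begin{proof}
Almost every linear form $t$ takes distinct values at the vertices of $K$, and we consider only such forms. For a non-empty face $G$ of $K$, let $v_t(G)$ be the vertex of $G$ where $t$ is minimal. Decompose each face $G$ into the pyramids with apex $v_t(G)$ over its facets. By induction on the dimension,
\begin{equation}\label{eq:pulling}
|K|=\frac1{n!}\sum\big|\det\big(v_t(G_1)-v_t(G_0),\dots,v_t(G_n)-v_t(G_0)\big)\big|,
\end{equation}
where the sum runs over the flags $G_0\subset\dots\subset G_n=K$, with $\dim G_i=i$.

Fix a flag, and translate $K$ so that $G_0=\{0\}$. The corresponding determinant is the Jacobian of the piecewise linear map $T(t)=(\min_{G_i}t)_{1\le i\le n}$. This map sends $(K-K)^*$ into the simplex $\{0\ge y_1\ge\dots\ge y_n\ge-1\}$, whose volume is $1/n!$.

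Moreover, $T$ is injective on the set where its Jacobian is non-zero. Indeed, let $t,t'$ be in this set with $T(t)=T(t')$, and suppose that $t=t'$ on $G_{i-1}$. If $t\ne t'$ on $G_i$, then we may assume that $t>t'$ on $G_i\setminus G_{i-1}$. Since the Jacobian is non-zero, $v_t(G_i)\notin G_{i-1}$. Hence $\min_{G_i}t'<\min_{G_i}t$, a contradiction. By induction on $i$, we get $t=t'$.

So the integral over $t\in(K-K)^*$ of each term of the sum in \eqref{eq:pulling} is at most $1/n!$, and the result follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:sym}]
Since $K-K=2K$, Proposition \ref{prop:winter} gives \eqref{eq:winter-sym}. Theorem \ref{thm:flags} with $\theta=4$ then gives
\[
P(K)\le\frac{2^n}{n!}\cdot\frac{\Phi(K)}{n!}\le\frac{f(K)^4}{7^n\,n!}.
\]
By \cite{O}, every symmetric convex body in $\R^n$ satisfies $P(K)\ge4^n/n!$. Hence $f(K)^4\ge28^n$, and it remains to note that $2.3^4<28$.
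\end{proof}

\begin{remark}
(i) If we use Kuperberg's bound $P(K)\ge\pi^n/n!$ instead of \cite{O}, we get $f(K)\ge(7\pi)^{n/4}>2.16^n$.\\
(ii) The inequality $\Phi(K)\ge2^nn!$ alone cannot give Conjecture \ref{conj}. A suitable cyclic polytope of dimension $n$ with $3n/2+O(\log n)$ vertices has at least $2^n$ facets, hence at least $2^nn!$ flags, but it has at most $(2\sqrt2+o(1))^n$ faces. Any base larger than $2\sqrt2$ therefore requires a further use of the symmetry.
\end{remark}

The symmetry enters the proof only through the volume of the difference body. For a general convex body, the ratio $|K-K|/|K|$ lies between $2^n$ and $\binom{2n}n=(4-o(1))^n$, and the upper bound is attained by simplices \cite{RS}. The next corollary shows that a polytope with $(2+o(1))^n$ faces must attain this upper bound to exponential order.

\begin{corollary}\label{cor:diff}
Let $K$ be a polytope of dimension $n$ in $\R^n$ and let $\theta\ge3$. Then
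\[
f(K)^\theta\ge\big(2^{\theta+2}-8\big)^n\frac{|K|}{|K-K|}.
\]
In particular, if $0<\delta\le2$ and $|K-K|\le(4-\delta)^n|K|$, then $f(K)\ge2^n(1+\delta/8)^{n/\log_2(16/\delta)}$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:winter} and the inequality \eqref{eq:mahler} for $K-K$ give $\Phi(K)/n!\ge4^n|K|/|K-K|$. The first assertion follows from Theorem \ref{thm:flags}. For the second one, choose $2^\theta=16/\delta$. Then $2^{\theta+2}-8=2^\theta(4-\delta/2)$, and $(4-\delta/2)/(4-\delta)\ge1+\delta/8$.
\end{proof}

We end with a functional form. Let $\f:\R^n\to\R\cup\{+\infty\}$ be a convex function whose epigraph $\Epi(\f)$ is a polyhedron. A face of $\f$ is a non-empty set of the form $\mathrm{argmin}(\f-\langle\cdot,y\rangle)$ with $y\in\R^n$, and $f(\f)$ denotes the number of these sets. If $\f$ is the norm whose unit ball is a symmetric polytope $K$, or if $\f$ is $0$ on $K$ and $+\infty$ outside, then $f(\f)=f(K)$.

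\begin{corollary}
Let $\f:\R^n\to\R\cup\{+\infty\}$ be an even convex function with polyhedral epigraph, such that $0<\int e^{-\f}<+\infty$. Then $f(\f)\ge28^{n/4}$.
\end{corollary}

\begin{proof}
Call a non-empty face of $\Epi(\f)$ vertical if it contains a vertical half-line. The other non-empty faces correspond bijectively to the faces of $\f$. The vertical ones correspond bijectively to the non-empty faces of the domain $\dom(\f)$. Each of the latter contains a face of $\f$ that meets its relative interior, so there are at most $f(\f)$ of them. Hence $\Epi(\f)$ has at most $2f(\f)$ non-empty faces.

Let $M>\f(0)$. By the assumption on the integral,
\[
L=\{(x,t)\in\R^n\times\R;\ \f(x)+|t|\le M\}
\]
is a symmetric polytope of dimension $n+1$. The smallest face of $L$ containing $(x,t)$ is determined by the smallest faces of $\Epi(\f)$ containing $(x,M-t)$ and $(x,M+t)$. These two faces coincide if $t=0$. If $t>0$, the second one is the smallest vertical face containing the first one, and the roles are reversed if $t<0$. Thus $f(L)\le6f(\f)$, and Theorem \ref{thm:sym} gives $6f(\f)\ge28^{n/4}$.

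We apply this inequality to the function $\f(x_1)+\dots+\f(x_m)$ on $\R^{mn}$, which has $f(\f)^m$ faces. Taking $m$-th roots and letting $m\to+\infty$ gives the result.
\end{proof}

\begin{thebibliography}{FHSZ}

\bibitem[BL]{BL} I. B\'ar\'any and L. Lov\'asz, Borsuk's theorem and the number of facets of centrally symmetric polytopes, \emph{Acta Math. Acad. Sci. Hungar.} 40 (1982), 323--329.

\bibitem[CP]{CP} G. R. Chambers and E. Portnoy, A note on Kalai's $3^d$ conjecture, preprint, 2022.

\bibitem[CY]{CY} T.-W. Chao and H.-H. H. Yu, Kruskal--Katona-type problems via the entropy method, \emph{J. Combin. Theory Ser. B} 169 (2024).

\bibitem[FN]{FN} M. Fradelizi and E. Nakhle, The functional form of Mahler's conjecture for even log-concave functions in dimension $2$, arXiv preprint, 2021.

\bibitem[FHSZ]{FHSZ} R. Freij, M. Henze, M. W. Schmitt and G. M. Ziegler, Face numbers of centrally symmetric polytopes produced from split graphs, \emph{Electron. J. Combin.} 20 (2013).

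\bibitem[IS]{IS} H. Iriyeh and M. Shibata, Symmetric Mahler's conjecture for the volume product in the $3$-dimensional case, \emph{Duke Math. J.} 169 (2020), 1077--1134.

\bibitem[Ka]{Ka} G. Kalai, The number of faces of centrally-symmetric polytopes, \emph{Graphs Combin.} 5 (1989), 389--391.

\bibitem[Ku]{Ku} G. Kuperberg, From the Mahler conjecture to Gauss linking integrals, \emph{Geom. Funct. Anal.} 18 (2008), 870--892.

\bibitem[Ma]{Mah} K. Mahler, Ein \"Ubertragungsprinzip f\"ur konvexe K\"orper, \emph{\v{C}asopis P\v{e}st. Mat. Fys.} 68 (1939), 93--102.

\bibitem[O]{O} OpenAI, The symmetric Mahler conjecture and its equality cases, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[RS]{RS} C. A. Rogers and G. C. Shephard, The difference body of a convex body, \emph{Arch. Math.} 8 (1957), 220--233.

\bibitem[SWZ]{SWZ} R. Sanyal, A. Werner and G. M. Ziegler, On Kalai's conjectures concerning centrally symmetric polytopes, \emph{Discrete Comput. Geom.} 41 (2009), 183--198.

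\bibitem[SW]{SW} R. Sanyal and M. Winter, Kalai's $3^d$ conjecture for unconditional and locally anti-blocking polytopes, \emph{Proc. Amer. Math. Soc.} 153 (2025).

\bibitem[St1]{St1} R. P. Stanley, On the number of faces of centrally-symmetric simplicial polytopes, \emph{Graphs Combin.} 3 (1987), 55--66.

\bibitem[St2]{St2} R. P. Stanley, Promotion and evacuation, \emph{Electron. J. Combin.} 16 (2009).

\bibitem[W]{W} M. Winter, A relation between Mahler volume and flag number for convex polytopes, arXiv:2610.09990.

\bibitem[Z]{Z} G. M. Ziegler, \emph{Lectures on Polytopes}, Graduate Texts in Mathematics 152, Springer, 1995.

\end{thebibliography}

\end{document}
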